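\documentclass[12pt,letterpaper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bpi}{\boldsymbol{\pi}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\mv}{mv}

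\title{Subexponential matching of weakly correlated\\ random graphs and hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give matching algorithmic and low-degree bounds for aligning two random graphs whose correlation is polynomially small. Let $\bA,\bB\sim G(n,n^{-\alpha})$ have edge correlation $\rho=n^{-\gamma}$ under a hidden permutation. The graphs determine the permutation when $\gamma<\min\{1/2,1-\alpha\}$, while Ding, Du and Li showed that polynomials of degree $O(1/\rho)$ cannot detect the correlation. Put $\beta=2\gamma/(1-\max\{\alpha-\gamma,0\})$. Throughout this range of $\gamma$ we prove that:
\begin{itemize}
\item the permutation can be recovered exactly in time $\exp(n^{\beta+o(1)})$ with high probability;
\item no polynomial of degree $n^{\beta-\varepsilon}$ separates $(\bA,\bB)$ from an independent pair;
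\item the same trade-off, with an explicit exponent, holds for uniform hypergraphs and for unequal edge densities.
\end{itemize}
The algorithm solves a packing linear program over a large family of balanced hypergraphs of prescribed density. The lower bound rests on an exact change of measure that removes all denser hypergraphs from the likelihood ratio.
\end{abstract}

\section{Introduction}

This paper is about the time needed to recover a hidden correspondence between two correlated random graphs, or more generally two $k$-uniform hypergraphs. The integer $k\geq2$ is fixed throughout.

Let $q_1,q_2\in(0,1/2]$ and $\rho>0$, with $\max\{q_1,q_2\}\geq n^{1-k}$. For every $e\in\binom{[n]}{k}$, independently, draw a pair $(\bA_e,\bB'_e)$ of Bernoulli variables with means $q_1,q_2$ and correlation $\rho$. Draw an independent uniform permutation $\bpi$ of $[n]$ and set $\bB_{\bpi(e)}=\bB'_e$. We view $\bA$ and $\bB$ as hypergraphs, write $\cP$ for their joint law, and write $\cQ$ for the law of an independent pair with the same marginals. The \emph{matching problem} is to find $\bpi$ from $(\bA,\bB)$. The \emph{detection problem} is to tell $\cP$ from $\cQ$.

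For graphs with $q_1=q_2=q$, this is the correlated Erd\H{o}s--R\'enyi model of Pedarsani and Grossglauser~\cite{PG}, a noisy average-case version of graph isomorphism. Its statistical thresholds are well understood~\cite{CK,WXY}. If $q=n^{-\alpha}$ and $\rho=n^{-\gamma}$, exhaustive search finds $\bpi$ with high probability (w.h.p.) when $\gamma<\min\{1/2,1-\alpha\}$, and nothing does when the inequality is reversed. Statistical limits of detection for hypergraphs were studied in~\cite{YS}.

Efficient algorithms need far more correlation. Mao, Wu, Xu and Yu~\cite{MWXY} match graphs in polynomial time when $\rho^2$ exceeds Otter's constant $0.338\ldots$; see~\cite{CWY} for a recent near-quadratic algorithm above the same threshold. Ding and Li~\cite{DL} handle every constant $\rho$ when $nq\geq n^{\Omega(1)}$. In two ranges of $q$, Barak, Chou, Lei, Schramm and Sheng~\cite{BCLSS} recover $\bpi$ in time $n^{O(\ln n)}$ for $\rho\geq(\ln n)^{-o(1)}$, and they detect polylogarithmically small correlation in time $n^{\rho^{-O(1)}}$. For smaller $\rho$, one can guess the images of some vertices and run a seeded algorithm~\cite{YG,MX}. For instance, counting common neighbours works with about $1/(\rho\min\{\rho,q\})$ seeds.

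The standard evidence for hardness in such problems comes from polynomials, with degree $D$ serving as a proxy for time $n^{\tilde O(D)}$~\cite{Hopkins}. Following~\cite{FP}, a polynomial $f$ in the entries of $\bA,\bB$ \emph{weakly separates} $\cP$ and $\cQ$ if $\EE_\cP f\neq\EE_\cQ f$ and
\[
\sqrt{\Var_\cP f}+\sqrt{\Var_\cQ f}=O\big(|\EE_\cP f-\EE_\cQ f|\big).
\]
It \emph{strongly separates} them if $O$ can be replaced by $o$.

\begin{theorem}[J. Ding, H. Du, Z. Li~\cite{DDL}]
\label{thm:DDL}
Let $k=2$ and $q_1=q_2$. No polynomial of degree $O(1/\rho)$ strongly separates $\cP$ and $\cQ$.
\end{theorem}

The computation behind this theorem can be pushed to degree about $\rho^{-2}$, where it diverges. The same paper gives a better bound when $nq=n^{o(1)}$, but only for degrees up to $\exp(o(\sqrt{\ln n}))$. So there is a large region between the efficient algorithms and the statistical threshold in which the complexity of matching was not known, even conjecturally up to the exponent. For $q=n^{-1/2}$ and $\rho=n^{-1/10}$, Theorem~\ref{thm:DDL} excludes degree $n^{1/10}$, whereas counting common neighbours takes time $\exp(n^{3/5+o(1)})$. We close this gap. In the example, the right exponent is $1/3$.

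Our results are governed by one quantity. Let
\[
r=\PP(\bA_e=\bB'_e=1),\qquad \Lambda=\frac{r}{q_1q_2},\qquad \theta=\frac{\ln\Lambda}{\ln n}.
\]
Since $1\leq\Lambda\leq1/\max\{q_1,q_2\}$, we have $0\leq\theta\leq k-1$. The \emph{signal at scale $K$} is
\[
S(K)=\rho^2K^{k-1-\theta}.
\]
Our first result says that a large signal at scale $K$ can be exploited in time $n^{O(K)}$. The parameters of the model are known to the algorithm.

\begin{theorem}
\label{thm:upper}
Let $K=K(n)\leq n$ be a positive integer with $S(K)\geq(\ln n)^{300k}$. There is a deterministic algorithm with running time $n^{O(K)}$ that outputs $\bpi$ w.h.p.
\end{theorem}

Our second result says that polynomials of degree $D$ see nothing when the signal at scale $D$ is small.

\begin{theorem}
\label{thm:lower}
There are $c,C>0$, depending only on $k$, such that the following holds. Suppose that $r\leq\frac34\min\{q_1,q_2\}$, $1\leq D\leq n$ and $S(D)\leq c$. Then every polynomial $f$ of degree at most $D$ satisfies
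\[
|\EE_\cP f-\EE_\cQ f|\leq C\sqrt{S(D)}\,\Big(\sqrt{\Var_\cP f}+\sqrt{\Var_\cQ f}\Big).
\]
\end{theorem}

The condition on $r$ asks for some noise, and it is automatic when $q_1=q_2$ and $\rho\leq1/2$. Thus, for every scale, the two theorems locate the critical value of $S$ up to a polylogarithmic factor. If $q_1=q_2=q$, then $\Lambda=1+\rho(1-q)/q$, and we get the following at once.

\begin{corollary}
\label{cor:main}
Let $q_1=q_2=n^{-\alpha+o(1)}$ and $\rho=n^{-\gamma+o(1)}$, where $0\leq\alpha<k-1$ and $\gamma>0$. Suppose that
\[
\beta:=\frac{2\gamma}{k-1-\max\{\alpha-\gamma,0\}}<1 .
\]
Then $\bpi$ can be recovered w.h.p.\ in time $\exp(n^{\beta+o(1)})$. For every fixed $\varepsilon>0$, no polynomial of degree at most $n^{\beta-\varepsilon}$ weakly separates $\cP$ and $\cQ$.
\end{corollary}

For graphs, $\beta<1$ means exactly that $\gamma<\min\{1/2,1-\alpha\}$, so the trade-off runs all the way to the statistical threshold. It has two branches. When $\gamma\geq\alpha$ we have $\beta=2\gamma$, and guessing seeds is optimal in the sense of the corollary. When $\gamma<\alpha$ we have $\beta=2\gamma/(1-\alpha+\gamma)$, and both a new algorithm and a new lower bound are needed. A trade-off of the same kind is known for sparse PCA~\cite{DKWB}. We stress that Theorem~\ref{thm:lower} concerns polynomials only. Its extrapolation to all algorithms is a heuristic, and general formulations of that heuristic have counterexamples~\cite{BHJK}.

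The proof of Theorem~\ref{thm:upper} starts from the method that Hershko and Zhukovskii~\cite{HZ} used to distinguish two independent sparse random graphs in first order logic. They construct a family of balanced graphs of a prescribed density, so large that some member appears in a random graph although each particular member is unlikely to. Their family is the range of a random construction in which extra edges are spread evenly along a cycle, an idea of Ruci\'nski and Vince~\cite{RV}. In graph matching, large families of rare graphs were introduced earlier in~\cite{BCLSS}, which is the closest algorithmic predecessor of our work. There the graphs have logarithmic size, must be asymmetric, and are constructed only for some densities.

Here is why such a family gives the threshold $S(K)\approx1$. There are roughly $K^{(k-1-\eta)K}$ hypergraphs with $K$ edges and $\eta K$ vertices, up to isomorphism. The expected number of their copies in the intersection of the correctly aligned $\bA$ and $\bB$, and the expected number of accidental common copies, are roughly
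\[
\big(K^{k-1-\eta}n^{\eta}r\big)^K\qquad\text{and}\qquad\big(K^{k-1-\eta}n^{2\eta}q_1q_2\big)^K .
\]
For $\Lambda\geq2$ and $\eta=\theta$, both bases are of order $S(K)$. If $S(K)$ is large, a slightly smaller $\eta$ keeps the first number large and makes the second one small.

Two new ingredients turn this count into an algorithm. One is a random hypergraph of any density, which we call a \emph{comb}. It is balanced and spread enough that the intersection can be almost tiled by combs. The other is a linear program that asks for an even fractional packing of common combs. It only needs the two copies of a common comb to occupy nearly the same \emph{set} of vertices, so no asymmetry is required.

For Theorem~\ref{thm:lower}, dense subgraphs must be discarded, as in~\cite{DDL}. Instead of conditioning on their absence, we reweight $\cP$ by a signed density that cancels their contribution exactly. This is in the spirit of the dual certificates of Sohn and Wein~\cite{SW} for estimation problems.

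Section~\ref{sec:comb} introduces the random comb. Theorem~\ref{thm:upper} is proved in Section~\ref{sec:upper}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. Section~\ref{sec:final} lists some remaining questions. Two routine steps of the algorithm are analysed in Appendix~\ref{app}.

\subsubsection*{Notations and conventions}

Random objects are usually set in boldface. All hypergraphs are $k$-uniform and are identified with their edge sets. For a set $F$ of edges, $e(F)$ is its size and $v(F)$ is the number of vertices that it covers. The binomial random hypergraph is denoted by $G^{(k)}(n,p)$. We put $\ell=\lceil\ln n\rceil$. Implicit constants depend only on $k$. Outside Section~\ref{sec:lower}, $n$ is assumed to be large in terms of $k$.

\section{The random comb}
\label{sec:comb}

Let $\cH$ be a family of hypergraphs on a common set $V$ of $v$ vertices, and let $N=\lfloor n/v\rfloor$. An \emph{$\cH$-factor} consists of members $H_1,\dots,H_N$ of $\cH$ and injections $x_1,\dots,x_N:V\to[n]$ with disjoint images, called \emph{blocks}. A hypergraph on $[n]$ \emph{contains} the factor if it contains every $x_i(H_i)$. This section is devoted to the following statement.

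\begin{theorem}
\label{thm:family}
Let $K$ be an integer with $\ell^4\leq K\leq n/\ell$, and let $1/\ell\leq\eta\leq k-1$. There are a set $V$ of size $v$, where $\eta K\leq v\leq\eta K+2K/\ell^2$, and a family $\cH$ of hypergraphs on $V$ with $K$ edges each, such that:
\begin{enumerate}
\item $|\cH|\leq K^{(k-1-\eta)K+1}$, and $\cH$ can be listed in time $n^{O(K)}$;
\item every $H\in\cH$ has maximum degree at most $\ell^3$, and $\eta\, e(F)\leq v(F)-1$ for all non-empty $F\subseteq H$;
\item if $\ell^{6k+2}K^{1-k}(K/n)^{\eta}\leq p\leq1$, then $G^{(k)}(n,p)$ contains an $\cH$-factor with probability at least $1/2$.
\end{enumerate}
\end{theorem}

We define the family in Subsection~\ref{sub:def}, establish its two main properties in Subsection~\ref{sub:prop}, and deduce the theorem in Subsection~\ref{sub:family}.

\subsection{Definition}
\label{sub:def}

Let $u=\lfloor\eta K\rfloor$, and call $0,1,\dots,u$ the \emph{spine vertices}. For $s\in[K]$ let
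\[
P_s=\big\{\lfloor(s-1)\eta\rfloor,\dots,\lfloor s\eta\rfloor\big\}.
\]
Then $1\leq|P_s|\leq k$ and $\sum_s|P_s|=K+u$. A spine vertex $i$ lies in $P_s$ exactly when $i/\eta\leq s<(i+1)/\eta+1$, so it lies in at most $\ell+2$ of these sets.

Let $\mathcal T$ be the bipartite graph that joins each index $s$ to the elements of $P_s$. It is connected, because $P_s$ meets $P_{s+1}$ and the sets $P_s$ cover the spine. It has $K+u+1$ nodes and $K+u$ edges. Hence $\mathcal T$ is a tree.

Let $Z_0,\dots,Z_{\ell-1}$ be disjoint sets of $t=\lceil K/\ell^3\rceil$ new vertices each, called \emph{anchors}. Let $V$ consist of the spine vertices and the anchors. Since $1+\ell t\leq2K/\ell^2$, its size $v=u+1+\ell t$ obeys the bounds in Theorem~\ref{thm:family}. In particular,
\begin{equation}
\label{eq:v}
K/\ell\leq v\leq kK\qquad\text{and}\qquad v\leq(1+2/\ell)\eta K .
\end{equation}

\begin{definition}
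A \emph{comb} is a hypergraph on $V$ with maximum degree at most $\ell^3$ whose edges are $P_s\cup T_s$, $s\in[K]$, where $T_s\subseteq Z_{s\bmod\ell}$ and $|T_s|=k-|P_s|$. The \emph{random comb} is obtained by choosing the sets $T_s$ uniformly and independently, and conditioning on the degree bound.
\end{definition}

\begin{remark}
The $K$ edges are distinct. Indeed, if $P_s=P_{s'}$ and $s<s'$, then $P_s$ is a singleton and $(s'-s)\eta<1$. So $s'-s<\ell$, and $T_s,T_{s'}$ are non-empty subsets of different sets $Z_j$.
\end{remark}

\begin{remark}
\label{rem:cond}
The event on which we condition has probability at least $1/2$. Spine vertices have degree at most $\ell+2$. Before conditioning, the degree of an anchor is a sum of independent indicators with mean at most $(K/\ell+1)k/t\leq2k\ell^2$. By Chernoff's bound, it exceeds $\ell^3$ with probability at most $2^{-\ell^3}$.
\end{remark}

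\subsection{Properties}
\label{sub:prop}

The first property is a strong form of balancedness. It holds because the edges advance along the spine at a constant rate.

\begin{prop}
\label{prop:balanced}
Every non-empty set $F$ of edges of a comb satisfies $\eta\,e(F)\leq v(F)-1$.
\end{prop}

\begin{proof}
The real intervals $[(s-1)\eta,s\eta)$ are disjoint and have length $\eta$. The $s$-th one is contained in $\bigcup_{i\in P_s}[i,i+1)$. Thus $F$ covers at least $\eta\,e(F)$ spine vertices, and we are done if it also covers an anchor.

Otherwise the vertex--edge incidence graph of $F$ is a subgraph of the tree $\mathcal T$. It has $e(F)+v(F)$ nodes and $k\,e(F)$ edges. Hence $v(F)-1\geq(k-1)e(F)\geq\eta\,e(F)$.
\end{proof}

The second property is the analogue, for a whole factor, of the edge-containment bound for the random balanced graph in~\cite{HZ}. Let $N=\lfloor n/v\rfloor$. Take independent random combs $\mathbf H_1,\dots,\mathbf H_N$ and an independent uniform injection $\boldsymbol\psi:[N]\times V\to[n]$. Let $\mathbf F$ be the union of the hypergraphs $\boldsymbol\psi(\{i\}\times\mathbf H_i)$, where the $i$-th comb is placed on the vertex set $\{i\}\times V$.

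\begin{prop}
\label{prop:spread}
For every $E\subseteq\binom{[n]}{k}$ we have $\PP(E\subseteq\mathbf F)\leq p_0^{e(E)}$, where
\[
p_0=\ell^{6k}K^{1-k}(K/n)^\eta.
\]
\end{prop}

\begin{proof}
Let $E$ have $m\geq1$ edges, $w$ vertices and $c$ connected components. We may assume that the probability is positive. Then every component embeds in a comb, and Proposition~\ref{prop:balanced} gives $\eta m\leq w-c$.

A \emph{placement} consists of an injection $g$ from the vertices of $E$ to $[N]\times V$, and of distinct pairs $(i_f,s_f)\in[N]\times[K]$ for $f\in E$. We require that $g(f)=\{i_f\}\times(P_{s_f}\cup T_f)$ for some $T_f\subseteq Z_{s_f\bmod\ell}$. The placement \emph{occurs} if $\boldsymbol\psi\circ g$ is the identity and, for each $f$, the comb $\mathbf H_{i_f}$ has $T_f$ as its $s_f$-th set of anchors. If $E\subseteq\mathbf F$, then some placement occurs.

Fix the set $X$ of vertices that $g$ sends to anchors, in one of at most $2^w$ ways, and let $a=\sum_{f\in E}|f\cap X|$.

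\textbf{Step 1: the probability of a placement.} The condition on $\boldsymbol\psi$ has probability $(n-w)!/n!\leq(\ee/n)^w$. At most $c$ combs are involved, and $\binom tj\geq(t/k)^j$ for $j\leq k$. By Remark~\ref{rem:cond}, the placement therefore occurs with probability at most
\[
(\ee/n)^w\,2^c\,(k\ell^3/K)^a .
\]

\textbf{Step 2: the number of placements.} Consider the incidence graph between the edges of $E$ and its vertices outside $X$. If a placement exists, this graph embeds in a disjoint union of copies of $\mathcal T$, so it is a forest. It has $m+w-|X|$ nodes and $km-a$ edges. Hence the number of its trees is
\[
b=w-|X|+a-(k-1)m .
\]
Choose the block of each component of $E$, in $N^c\leq(n\ell/K)^c$ ways. Choose $s_f$ for one edge $f$ in each tree, in $K^b$ ways. Moving along the trees, each further node has at most $\ell+2$ possible positions. Finally, each vertex of $X$ has at most $\ell t\leq K$ positions. So there are at most
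\[
(n\ell/K)^c\,K^{b+|X|}\,(\ell+2)^{m+w}
\]
placements.

Multiply the two bounds and sum over $X$. Since $c\leq m$ and $w,a\leq km$, we get
\begin{align*}
\PP(E\subseteq\mathbf F)&\leq\big(2^k\cdot2\ell\cdot\ee^k(\ell+2)^{k+1}(k\ell^3)^k\big)^m\,K^{-(k-1)m}\,(K/n)^{w-c}\\
&\leq\big(\ell^{6k}K^{1-k}(K/n)^\eta\big)^m.\qedhere
\end{align*}
\end{proof}

\subsection{The family $\cH$}
\label{sub:family}

Let $\cH$ be the family of all combs. As $\sum_s|T_s|=(k-1)K-u$ and $t\leq K$, there are at most $K^{(k-1)K-u}$ choices of the sets $T_s$. This gives the first assertion of Theorem~\ref{thm:family}. The second one is Proposition~\ref{prop:balanced} together with the definition of a comb. For the third we use the fractional expectation-threshold theorem~\cite[Theorem~1.1]{FKNP}, in its usual formulation for spread measures.

\begin{theorem}[K. Frankston, J. Kahn, B. Narayanan, J. Park~\cite{FKNP}]
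There is an absolute constant $C_0$ with the following property. Let $\mathbf F$ be a random subset of a finite set $\Omega$, always of size at most $M$, where $M\geq2$. Suppose that $\PP(E\subseteq\mathbf F)\leq p_0^{|E|}$ for all $E\subseteq\Omega$, and let $C_0p_0\ln M\leq p\leq1$. Then, with probability at least $1/2$, the binomial random subset of $\Omega$ with density $p$ contains a possible value of $\mathbf F$.
\end{theorem}

Our $\mathbf F$ has $NK\leq n^2$ edges, and $C_0\ln(n^2)\leq\ell^2$. So the third assertion follows from Proposition~\ref{prop:spread}, and Theorem~\ref{thm:family} is proved.

\section{The upper bound}
\label{sec:upper}

We now prove Theorem~\ref{thm:upper}. In the analysis we relabel $\bB$ so that $\bpi=\id$. All claims below hold for every way of breaking ties, so the relabelling is harmless. Let
\[
\mu=r-q_1q_2,\qquad \iota=\frac{\mu^2}{r}=\frac{\rho^2(1-q_1)(1-q_2)}{\Lambda}.
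\]
Then $\rho^2/(4\Lambda)\leq\iota\leq r$. Since $\Lambda=n^\theta$, the assumption of the theorem gives
\begin{equation}
\label{eq:signal}
\ell^{299k}\leq S(K)\leq4\iota K^{k-1}(n/K)^\theta .
\end{equation}
In particular, $\iota n^{k-1}\geq\ell^2$.

The next two propositions follow from Chernoff-type bounds, and their proofs are deferred to Appendix~\ref{app}. We write $\mv(\sigma)$ for the number of points moved by a permutation $\sigma$.

\begin{prop}[Guessing seeds]
\label{prop:seeds}
If $\iota K^{k-1}\geq\ell^2$, then $\bpi$ can be found w.h.p.\ in time $n^{O(K)}$.
\end{prop}

\begin{prop}[Refinement]
\label{prop:refine}
Let $\Lambda\geq2$ and $\iota n^{k-1}\geq\ell^2$. There is a polynomial time algorithm such that w.h.p., for every permutation $\sigma$ that agrees with $\bpi$ on at least $n/2$ points, its output on $(\bA,\bB,\sigma)$ is $\bpi$.
\end{prop}

By Proposition~\ref{prop:seeds}, we may assume that $\iota K^{k-1}<\ell^2$. Then~\eqref{eq:signal} gives $(n/K)^\theta\geq\ell^{298k}$, so $\Lambda\geq2$ and $K\leq n/\ell$. By Proposition~\ref{prop:refine}, it remains to find a permutation $\sigma$ with $\mv(\sigma)\leq n/2$.

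\subsection{A suitable family of combs}

Since $\Lambda\geq2$, we have $\mu\geq r/2$ and $\iota\geq r/4$. Thus $rK^{k-1}<4\ell^2$. Also $K^{k-1}\geq S(K)$, so $K\geq\ell^4$. Put $L=\ell^{8k}$, and let $\eta$ be the least positive multiple of $\ell^{-2}$ with $rK^{k-1}(n/K)^\eta\geq L$. Then
\begin{equation}
\label{eq:eta}
L\leq rK^{k-1}(n/K)^\eta\leq2L .
\end{equation}
The left inequality implies $(n/K)^\eta\geq\ee$, and hence $\eta\geq1/\ell$. The right inequality, together with~\eqref{eq:signal} and $\iota\leq r$, implies $(n/K)^{\theta-\eta}\geq S(K)/(8L)\geq\ell^{260k}$. Therefore $\eta<\theta\leq k-1$ and
\begin{equation}
\label{eq:Gamma}
\Gamma:=\Lambda n^{-\eta}=n^{\theta-\eta}\geq\ell^{260k}.
\end{equation}
Let $V$, $v$ and $\cH$ be given by Theorem~\ref{thm:family} for these $K$ and $\eta$, and let $N=\lfloor n/v\rfloor$. By~\eqref{eq:v}, $v/n\leq k/\ell$.

\begin{definition}
A pair $(U,U')$ of subsets of $[n]$ is a \emph{twin} if there are $H\in\cH$ and bijections $x:V\to U$ and $y:V\to U'$ with $x(H)\subseteq\bA$ and $y(H)\subseteq\bB$. A probability distribution of a twin $(\bU,\bU')$ is \emph{even} if
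\[
\PP(b\in\bU')\leq\frac1N\quad\text{for all }b,\qquad\quad \PP(a,a'\in\bU)\leq\frac1{3N}\quad\text{for all }a\neq a'.
\]
\end{definition}

Our algorithm is the following.
\begin{enumerate}
\item List all twins by trying every triple $(H,x,y)$.
\item Find an even distribution by linear programming. If there is none, output an arbitrary permutation.
\item Put $p(a,b)=\PP(a\in\bU,\ b\in\bU')$, and find a permutation $\sigma$ that maximizes $\sum_ap(a,\sigma(a))$.
\item Apply Proposition~\ref{prop:refine} to $\sigma$.
\end{enumerate}
There are $n^{O(K)}$ triples, the linear program has $O(n^2)$ constraints besides non-negativity, and Step~3 is an assignment problem. So the running time is $n^{O(K)}$. Correctness rests on two properties of the pair $(\bA,\bB)$:
\begin{description}
\item[(A)] there is an even distribution on twins;
\item[(B)] every twin $(U,U')$ satisfies $|U\cap U'|\geq0.9v$.
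\end{description}

\begin{lemma}
\label{lem:round}
If (A) and (B) hold, then the permutation found in Step~3 satisfies $\mv(\sigma)\leq n/2$.
\end{lemma}

\begin{proof}
Put $d_b=1/N-p(b,b)\geq0$. By (B) and the inequalities $Nv\leq n<(N+1)v$,
\[
\sum_bd_b=\frac nN-\EE|\bU\cap\bU'|\leq0.1v+\frac vN\leq\frac{0.1n+v}{N}.
\]
For $a\neq b$ we have
\[
p(a,b)\leq\PP(a,b\in\bU)+\PP(b\in\bU'\setminus\bU)\leq\frac1{3N}+d_b .
\]
Comparing $\sigma$ with the identity gives
\[
0\leq\sum_{b:\,\sigma(b)\neq b}\big(p(\sigma^{-1}(b),b)-p(b,b)\big)\leq2\sum_bd_b-\frac{2\mv(\sigma)}{3N}.
\]
Hence $\mv(\sigma)\leq0.3n+3v\leq n/2$.
\end{proof}

\subsection{Proof of Properties (A) and (B)}

\begin{lemma}
\label{lem:A}
W.h.p.\ Property (A) holds.
\end{lemma}

\begin{proof}
The hypergraph $\bA\cap\bB$ is distributed as $G^{(k)}(n,r)$. We can couple it to contain $\ell$ independent copies of $G^{(k)}(n,r/\ell)$. By~\eqref{eq:eta} and Theorem~\ref{thm:family}, each copy contains an $\cH$-factor with probability at least $1/2$. Call such copies \emph{successful}. W.h.p.\ at least $\ell/4$ copies are successful. In each of them, independently, select one of the contained $\cH$-factors uniformly at random.

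Fix $a\neq a'$. By symmetry, a given copy is successful and places $a,a'$ in one block with probability at most $N\binom v2/\binom n2\leq v/n\leq k/\ell$. This happens in at least $\ell/12$ copies with probability at most
\[
2^\ell(k/\ell)^{\ell/12}=o(n^{-2}).
\]
So w.h.p.\ every pair of vertices shares a block in at most a third of the selected factors.

Now choose a selected factor uniformly, choose one of its $N$ blocks $\bU$ uniformly, and put $\bU'=\bU$. This is an even distribution on twins.
\end{proof}

\begin{lemma}
\label{lem:B}
W.h.p.\ Property (B) holds.
\end{lemma}

\begin{proof}
We bound the expected number of triples $(H,x,y)$ that violate (B). Fix $H\in\cH$ and an injection $x:V\to[n]$. For an injection $y:V\to[n]$ let
\[
W=\{z\in V:y(z)\in x(V)\},\qquad J=\{f\in H:y(f)\in x(H)\}.
\]
Then $|W|=|x(V)\cap y(V)|$, all edges of $J$ lie in $W$, and
\[
\PP\big(x(H)\subseteq\bA,\ y(H)\subseteq\bB\big)=(q_1q_2)^K\Lambda^{e(J)}.
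\]

\begin{claim}
For given $(W,J)$ with $|W|\leq0.9v$, the sum of these probabilities over $y$ is at most $n^v(k\ell^3)^v(q_1q_2)^K\Gamma^{0.95K}$.
\end{claim}

\begin{proof}
Let $c$ be the number of components of the hypergraph $(W,J)$, including isolated vertices. The first vertex of a component has at most $v$ possible images. Each later one can be taken to share an edge of $J$ with an earlier one, and then it has at most $k\ell^3$ possible images, by the degree bound in $x(H)$. So there are at most $n^{v-|W|}v^c(k\ell^3)^v$ maps $y$.

Balancedness, applied to every component, gives $\eta\,e(J)\leq|W|-c$. Therefore
\[
\Lambda^{e(J)}=n^{\eta e(J)}\Gamma^{e(J)}\leq n^{|W|-c}\,\Gamma^{|W|/\eta}.
\]
It remains to use $v\leq n$ and the bound $|W|/\eta\leq0.95K$, which follows from~\eqref{eq:v}.
\end{proof}

There are at most $K^{(k-1-\eta)K+1}$ choices of $H$, at most $n^v$ choices of $x$, and at most $2^{v+K}$ choices of $(W,J)$. Moreover, $v\leq kK$, $K\leq2^K$, and $n^{2v}\leq n^{2\eta K+4K/\ell^2}\leq(\ee\,n^{2\eta})^K$. Thus the expected number of violating triples is at most
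\[
\Big(\ee\,2^{k+2}(k\ell^3)^k\cdot K^{k-1-\eta}n^{2\eta}q_1q_2\cdot\Gamma^{0.95}\Big)^K .
\]
By~\eqref{eq:eta},
\[
K^{k-1-\eta}n^{2\eta}q_1q_2=rK^{k-1}(n/K)^\eta\cdot\frac{n^\eta}{\Lambda}\leq\frac{2L}{\Gamma}.
\]
So, by~\eqref{eq:Gamma}, the expectation is at most $(\ell^{12k}\Gamma^{-1/20})^K\leq\ell^{-kK}=o(1)$.
\end{proof}

Lemmas~\ref{lem:round}, \ref{lem:A} and~\ref{lem:B} complete the proof of Theorem~\ref{thm:upper}.

\begin{remark}
The algorithm also solves the detection problem: accept $\cP$ if its output aligns at least $\binom nk(q_1q_2+\mu/2)$ edges. Under $\cP$, the permutation $\bpi$ does so w.h.p. Under $\cQ$, a fixed permutation does so with probability $\exp(-\Omega(\iota n^k))=o(1/n!)$.
\end{remark}

\section{A lower bound for polynomials}
\label{sec:lower}

This section contains the proof of Theorem~\ref{thm:lower}. Call a hypergraph $H$ on $[n]$ \emph{light} if $\theta\,e(F)\leq v(F)$ for all $F\subseteq H$. We split the bias of a polynomial into two parts. Light hypergraphs are charged to its variance under $\cQ$, and all other hypergraphs are charged to its variance under $\cP$.

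\subsection{A change of measure}

For $F\subseteq\binom{[n]}k$ let
\[
\kappa(F)=\sum_{\substack{F'\subseteq F\\F'\text{ light}}}(-1)^{e(F)-e(F')}.
\]
Then $\kappa(\emptyset)=1$ and $|\kappa(F)|\leq2^{e(F)}$. By M\"obius inversion, $\sum_{F\subseteq H}\kappa(F)$ equals $1$ if $H$ is light, and $0$ otherwise. Define
\[
\Sigma_1=\sum_{[H]}\rho^{2e(H)},\qquad \Sigma_2=\sum_{F}\kappa(F)^2\left(\frac{10\rho^2}{\Lambda}\right)^{e(F)}.
\]
The first sum is over isomorphism classes of light hypergraphs with between $1$ and $D$ edges. The second is over all $F\subseteq\binom{[n]}k$ with between $1$ and $D$ edges.

\begin{lemma}
\label{lem:dual}
If $r\leq\frac34\min\{q_1,q_2\}$, then every polynomial $f$ of degree at most $D$ satisfies
\[
|\EE_\cP f-\EE_\cQ f|\leq\sqrt{\Sigma_1\Var_\cQ f}+\sqrt{\Sigma_2\Var_\cP f}.
\]
\end{lemma}

\begin{proof}
Let $\chi_e(\bA)=(\bA_e-q_1)/\sqrt{q_1(1-q_1)}$, and define $\chi_e(\bB)$ in the same way with $q_2$. A subscript $F$ will denote the product over $e\in F$. The functions $\chi_F(\bA)\chi_{F'}(\bB)$ are orthonormal under $\cQ$.

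Condition on $\bpi=\pi$ and put $Y_e=\rho\chi_e(\bA)\chi_{\pi(e)}(\bB)$. The conditional law of $(\bA,\bB)$ has density $\prod_e(1+Y_e)$ with respect to $\cQ$. The factor $1+Y_e$ equals $\Lambda$ if both edges are present, and it is at least $1$ if both are absent. In the other two cases it is at least $1/4$, by the assumption on $r$. So we can define
\[
\varphi_e=\frac{Y_e}{1+Y_e}.
\]
Given $\bpi=\pi$, these variables are independent, with mean $\EE_\cQ Y_e=0$ and second moment
\[
\EE_\cQ\frac{Y_e^2}{1+Y_e}\leq\rho^2\left(\frac1\Lambda+4q_1+4q_2+q_1q_2\right)\leq\frac{10\rho^2}{\Lambda}.
\]
Here we used $q_1,q_2\leq1/\Lambda$. Let
\[
\mathbf g=\sum_{1\leq e(F)\leq D}\kappa(F)\varphi_F,
\]
which is a function of $(\bpi,\bA,\bB)$. Then $\EE_\cP\mathbf g=0$ and $\EE_\cP\mathbf g^2\leq\Sigma_2$. For fixed $\pi$ we have the identity
\[
(1+\mathbf g)\prod_e(1+Y_e)=\sum_{e(F)\leq D}\kappa(F)Y_F\prod_{e\notin F}(1+Y_e)=\sum_HY_H\sum_{\substack{F\subseteq H\\e(F)\leq D}}\kappa(F).
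\]
If $e(H)>D$, then $Y_H$ is orthogonal to $f$ under $\cQ$. If $e(H)\leq D$, the inner sum is the indicator that $H$ is light. Averaging over $\pi$, we obtain
\[
\EE_\cP[(1+\mathbf g)f]=\EE_\cQ[(1+\mathbf h)f],\qquad\text{where}\quad
\mathbf h=\sum_{\substack{H\text{ light}\\1\leq e(H)\leq D}}\frac{\rho^{e(H)}}{n_H}\,\chi_H(\bA)\sum_{H'\cong H}\chi_{H'}(\bB)
\]
and $n_H$ is the number of copies of $H$ on $[n]$. By orthonormality, $\EE_\cQ\mathbf h=0$ and $\EE_\cQ\mathbf h^2=\sum_H\rho^{2e(H)}/n_H=\Sigma_1$. Finally,
\[
\EE_\cP f-\EE_\cQ f=\EE_\cQ[\mathbf h\,(f-\EE_\cQ f)]-\EE_\cP[\mathbf g\,(f-\EE_\cP f)],
\]
and the lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Counting light and dense hypergraphs}

By Lemma~\ref{lem:dual}, it suffices to show that $\Sigma_1$ and $\Sigma_2$ are $O(S(D))$ when $S(D)$ is below a small constant. In what follows, $C_1,C_2,\dots$ depend only on $k$.

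\begin{lemma}
$\Sigma_1=O(S(D))$.
\end{lemma}

\begin{proof}
We first count isomorphism classes of connected light hypergraphs with $m\leq D$ edges and $w$ vertices. Here $\theta m\leq w\leq km$. Run a breadth-first search, number the vertices in order of discovery, and at each vertex list the edges through it that have not yet been listed.

The numbers of edges listed at the $w$ vertices can be chosen in at most $2^{m+w}$ ways. Each edge has $k-1$ further entries. Exactly $w-1$ of these $(k-1)m$ entries are newly discovered vertices, and their positions can be chosen in at most $2^{(k-1)m}$ ways. Every other entry has at most $w$ values. So the number of classes is at most
\[
2^{km+w}\,w^{(k-1)m-w+1}\leq2^{2km}\cdot km\cdot(kD)^{(k-1-\theta)m}.
\]
Summing over $w$, the connected classes with $m$ edges contribute at most $(C_1S(D))^m$ to $\Sigma_1$. If $S(D)$ is small enough, their total contribution is at most $2C_1S(D)$.

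The components of a light hypergraph are light, and $\rho^2\leq S(D)\leq1/2$. Therefore
\[
1+\Sigma_1\leq\prod_{[H]\text{ connected}}\big(1-\rho^{2e(H)}\big)^{-1}\leq\exp(4C_1S(D)),
\]
where the product is over connected light classes with between $1$ and $D$ edges.
\end{proof}

\begin{lemma}
$\Sigma_2=O(S(D))$.
\end{lemma}

\begin{proof}
We start by showing that only dense hypergraphs contribute.

\begin{claim}
If $F\neq\emptyset$ and $\kappa(F)\neq0$, then $v(F)<\theta\,e(F)$.
\end{claim}

\begin{proof}
Call a hypergraph \emph{critical} if it is not light but all its proper subsets are light. Suppose that an edge $e\in F$ lies in no critical subset of $F$. Then, for $F'\subseteq F\setminus\{e\}$, the set $F'$ is light if and only if $F'\cup\{e\}$ is. The terms of $\kappa(F)$ then cancel in pairs. So $F$ is a union of critical hypergraphs.

Let $\xi(G)=\theta\,e(G)-v(G)$. If $M$ is critical, then $\xi(M)>0$ and $\xi\leq0$ on proper subsets of $M$. For $M\not\subseteq G$ this gives
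\[
\xi(G\cup M)\geq\xi(G)+\xi(M)-\xi(G\cap M)>\xi(G).
\]
Adding the critical subsets of $F$ one at a time, we get $\xi(F)>0$.
\end{proof}

Let $m\leq D$ and $w<\theta m\leq(k-1)m$. The number of hypergraphs on $[n]$ with $m$ edges that cover exactly $w$ vertices is at most
\[
\binom nw\binom{w^k}{m}\leq\Big(\frac{\ee n}{w}\Big)^w\big(\ee k\,w^{k-1}\big)^m\leq C_2^m\,n^wD^{(k-1)m-w}.
\]
In the last step we used $w\leq kD$ and $(k-1)m-w\geq0$. Since $D\leq n$ and $w<\theta m$,
\[
n^wD^{(k-1)m-w}\leq\big(D^{k-1}(n/D)^\theta\big)^m=\big(\Lambda D^{k-1-\theta}\big)^m .
\]
Multiply by $4^m(10\rho^2/\Lambda)^m$ and sum over the at most $km$ values of $w$. This gives $\Sigma_2\leq\sum_{m\geq1}(C_3S(D))^m$, as required.
\end{proof}

Theorem~\ref{thm:lower} is proved.

\section{Final remarks}
\label{sec:final}

We have shown that the single quantity $\rho^2K^{k-1-\theta}$ decides, up to polylogarithmic factors, between exact matching in time $n^{O(K)}$ and the failure of polynomials of degree $K$. The critical density $1/\theta$ enters both proofs. The algorithm uses combs that are just denser than this, and the lower bound discards exactly the hypergraphs that have a denser part.

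Theorem~\ref{thm:upper} allows $r=q_1$, in which case $\bA$ is a random spanning subgraph of a relabelled $\bB$. For graphs with $q_i=n^{-\alpha_i}$ and $0<\alpha_2<\alpha_1<1$, it solves this subgraph isomorphism problem in time $\exp(n^{(\alpha_1-\alpha_2)/(1-\alpha_2)+o(1)})$. Theorem~\ref{thm:lower} matches the exponent when $r=\frac34q_1$, but its proof breaks down in the noiseless case. It would be interesting to know whether that case is easier.

We did not optimize the power of the logarithm in Theorem~\ref{thm:upper}, and the theorem says nothing when the average degree is a small power of $\ln n$. We also have not shown that a single polynomial of degree $n^{\beta+\varepsilon}$ separates $\cP$ and $\cQ$, since our algorithm is not of that form. Finally, a lower bound with the exponent $\beta$ for the sum-of-squares hierarchy would be stronger evidence that the algorithm is optimal.

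\appendix

\section{Guessing seeds and refinement}
\label{app}

Here we prove Propositions~\ref{prop:seeds} and~\ref{prop:refine}. Neither algorithm is new: the first counts witnesses as in~\cite{YG}, and the second is a projected power iteration~\cite{OV} (see also the refinement step in~\cite{MRT}). We include the analysis because we need it for hypergraphs with vanishing correlation. As before, $\bpi=\id$. We put $\bB_f=0$ when $f$ has fewer than $k$ elements.

The following tail bound is proved by the colouring argument of~\cite{Janson}.

\begin{lemma}
\label{lem:tail}
Let $\mathbf X_1,\dots,\mathbf X_M$ be variables of the form $\bA_e(\bB_f-\bB_{f'})$, such that every $k$-set appears in at most $3k$ of them. If $\sum_i\EE\mathbf X_i\geq\delta\mu M$, where $0<\delta\leq1$, then
\[
\PP\Big(\sum_i\mathbf X_i\leq0\Big)\leq\exp\left(-\frac{\delta^2\iota M}{72k}\right).
\]
\end{lemma}

\begin{proof}
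Each variable shares a $k$-set with fewer than $9k$ others. So the variables split into $9k$ classes, each consisting of independent variables. We have $|\mathbf X_i|\leq1$ and $\EE\mathbf X_i^2\leq2r$. Hence $\EE\,\ee^{-\lambda\mathbf X_i}\leq\exp(-\lambda\EE\mathbf X_i+2\lambda^2r)$ for $0\leq\lambda\leq1$. By H\"older's inequality,
\[
\EE\exp\Big(-\frac{\lambda}{9k}\sum_i\mathbf X_i\Big)\leq\prod_i\big(\EE\,\ee^{-\lambda\mathbf X_i}\big)^{1/(9k)}\leq\exp\left(\frac{(2\lambda^2r-\lambda\delta\mu)M}{9k}\right).
\]
Take $\lambda=\delta\mu/(4r)$ and apply Markov's inequality.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:seeds}}

Go through all injections $g:[K]\to[n]$. Extend $g$ by sending each $a\notin[K]$ to a vertex $b\notin g([K])$ that maximizes
\[
\sum_{T\in\binom{[K]}{k-1}}\bA_{T\cup\{a\}}\bB_{g(T)\cup\{b\}} .
\]
Among the extensions that are permutations, output one that maximizes the overlap $\sum_e\bA_e\bB_{g(e)}$. This takes time $n^{O(K)}$.

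First let $g$ be the identity on $[K]$, and let $a\neq b$ lie outside $[K]$. The variables $\bA_{T\cup\{a\}}(\bB_{T\cup\{a\}}-\bB_{T\cup\{b\}})$ have mean $\mu$, and there are $\Omega(K^{k-1})$ of them. By Lemma~\ref{lem:tail}, their sum is positive with probability $1-\exp(-\Omega(\ell^2))$. So w.h.p.\ this $g$ is extended to $\id$.

It remains to show that w.h.p.\ $\id$ is the only permutation with maximum overlap. Let $\mv(\sigma)=h>0$. If $\sigma(a)\neq a$, then $\sigma$ moves every $k$-set that contains $a$ and avoids $\sigma(a)$. Thus it moves at least $\frac hk\binom{n-2}{k-1}$ of the $k$-sets. The difference between the overlaps of $\id$ and $\sigma$ is the sum of $\bA_e(\bB_e-\bB_{\sigma(e)})$ over these sets, and each term has mean $\mu$. Since $\iota n^{k-1}\geq\ell^2$, Lemma~\ref{lem:tail} shows that the difference is positive with probability $1-\exp(-\Omega(h\ell^2))$. There are at most $n^h$ such permutations, and the union bound completes the proof.

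\subsection{Proof of Proposition~\ref{prop:refine}}

For permutations $\sigma,\tau$ let
\[
\Phi(\sigma,\tau)=\sum_{a\in[n]}\ \sum_{T\in\binom{[n]\setminus\{a\}}{k-1}}\bA_{T\cup\{a\}}\bB_{\sigma(T)\cup\{\tau(a)\}} .
\]
One round of the algorithm replaces $\sigma$ by a permutation $\tau$ that maximizes $\Phi(\sigma,\tau)$, which is an assignment problem. We perform $2\ell$ rounds. It suffices to show that w.h.p.\ $\Phi(\sigma,\id)>\Phi(\sigma,\tau)$ for all $\sigma$ and all $\tau\neq\id$ with $\mv(\sigma)\leq\min\{n/2,\,2\mv(\tau)\}$. Indeed, each round then either returns $\id$ or at least halves the number of moved points.

Fix such a pair and let $h=\mv(\tau)$. The difference $\Phi(\sigma,\id)-\Phi(\sigma,\tau)$ is the sum of the $M=h\binom{n-1}{k-1}$ variables
\[
\bA_{T\cup\{a\}}\big(\bB_{\sigma(T)\cup\{a\}}-\bB_{\sigma(T)\cup\{\tau(a)\}}\big),\qquad\tau(a)\neq a,\quad a\notin T .
\]
Every $k$-set appears at most $k$ times in each of the three roles.

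Fix $a$. All but $O(n^{k-2})$ sets $T$ satisfy $a,\tau(a)\notin\sigma(T)$ and $\tau(a)\notin T$. For these sets $\sigma(T)\cup\{\tau(a)\}\neq T\cup\{a\}$, so the variable has non-negative mean. The mean is $\mu$ whenever $T$ consists of fixed points of $\sigma$ other than $a$ and $\tau(a)$, and there are at least $\binom{\lceil n/2\rceil-2}{k-1}$ such sets. Each exceptional variable has mean at least $-r$, and $r\leq2\mu$ because $\Lambda\geq2$. Hence the total mean is at least $2^{-k}\mu M$.

By Lemma~\ref{lem:tail}, the difference is positive with probability $1-\exp(-\Omega(h\ell^2))$. For each $h$ there are at most $n^{4h}$ pairs $(\sigma,\tau)$, and the union bound finishes the proof.

\end{document}
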